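# Smoothly trivial symplectomorphisms of rational and ruled surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every rational or ruled symplectic 4-manifold, a symplectomorphism homotopic to the identity is symplectically isotopic to a product of squared Dehn twists and elliptic twists. Over a base of genus at least two, elliptic twists are not needed. This proves the symplectic isotopy conjecture for ruled surfaces. On rational surfaces they can be needed: for $n\ge10$ and an open set of symplectic classes, $\mathbb{CP}^2\#n\overline{\mathbb{CP}}{}^2$ has no Lagrangian sphere, yet its symplectic Torelli group is infinitely generated.

## 1. Introduction

Let $(X,\omega)$ be a closed rational or ruled symplectic 4-manifold, possibly blown up, of genus $g=b_1(X)/2$. Put
$$K(X,\omega)=\ker\big(\pi_0\mathrm{Symp}(X,\omega)\to\pi_0\mathrm{Diff}(X)\big).$$
Shevchishin's main theorem [Sh, Theorem 1(ii)] says that a symplectomorphism lies in $K(X,\omega)$ if it acts trivially on $\pi_1,\pi_2,H_2$ and its secondary class $\tilde w_2$ vanishes. For rational $X$, this identifies $K(X,\omega)$ with the *Torelli group* of homologically trivial symplectic mapping classes. We describe these maps up to symplectic isotopy.

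We identify $H_2$ with $H^2$. Up to diffeomorphism and scale, every symplectic form on $X_n=\mathbb{CP}^2\#n\overline{\mathbb{CP}}{}^2$ is a blow-up form whose class $H-\sum m_iE_i$ is *reduced*:
$$m_1\ge\dots\ge m_n>0,\qquad m_1+m_2+m_3\le1. \tag{1}$$
Here $m_i=0$ for $i>n$. For $n\ge3$, every reduced class of positive square occurs [LL, KK]. Put
$$\varphi=3-m_1-\dots-m_9>0 .$$

### Previous results

* Donaldson asked whether the Torelli group is generated by squared Dehn twists along Lagrangian spheres. Li–Li–Wu [LLW] answered this affirmatively for rational surfaces with $m_1+\dots+m_n<3$. They note that a positive answer has long been expected for rational surfaces.
* The known closed counterexamples are not rational. See [KLMM], which also reports a counterexample of Du–Li on a blown-up K3 surface. Infinite generation is known for some K3 surfaces [ShS].
* The symplectic isotopy conjecture for ruled surfaces (see [MS1, Problem 14] and [SS]) predicts $K=1$ for $S^2$-bundles. It is known for $g=0$ [Gr, AM] and $g=1$ [M3, SS]. For $g\ge2$, the results of [M3, Bu] require the base to be large compared with the fibre.
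* Shevchishin–Smirnov [SS] introduced elliptic twists and found nontrivial ones on a blown-up ruled surface of genus one.

We recall their construction. Let $C$ be a class with $C^2=-1$ and $[\omega]\cdot C\le0$. Take a small disc of tamed almost complex structures, transverse at its centre to the codimension-two locus where $C$ is represented by an embedded holomorphic torus. Suppose the structures on the boundary circle are tamed by forms isotopic to $\omega$. Moser's argument turns this circle into an element of $K(X,\omega)$, called an *elliptic twist*.

### New results

**Theorem A.** *Let $(X,\omega)$ be rational or ruled. Let $f$ be a symplectomorphism homotopic to the identity; if $g=0$, assume only that $f$ acts trivially on homology.*

1. *$f$ is symplectically isotopic to a product of squared Dehn twists, elliptic twists and their inverses. In particular, these twists generate $K(X,\omega)$.*
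2. *If $g\ge2$, squared Dehn twists suffice. In particular, $K(X,\omega)=1$ for every symplectic form on an $S^2$-bundle over a surface of genus $g\geq2$.*
3. *If $X=X_n$ and $[\omega]$ is reduced with $m_{10}<\varphi$, squared Dehn twists suffice.*

Part (1) refines the conclusion of Shevchishin's theorem from smooth to symplectic isotopy. Part (2) completes the symplectic isotopy conjecture for ruled surfaces. Part (3) weakens the hypothesis of [LLW] to $m_1+\dots+m_{10}<3$. The next theorem shows that the bound on $m_{10}$ is sharp up to a factor of three.

**Theorem B.** *Let $n\ge10$, and let $[\omega]$ be reduced with $m_{10}>3\varphi$. Then $K(X_n,\omega)$ surjects onto a free abelian group of infinite rank. In particular, $\pi_0\mathrm{Symp}(X_n,\omega)$ is not finitely generated.*

*If the inequalities (1) are strict, then $(X_n,\omega)$ contains no Lagrangian sphere. Thus Donaldson's question has a negative answer for rational surfaces.*

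For example, take $n=10$ and a reduced class near $m_1=\dots=m_9=0.333$, $m_{10}=0.01$. We do not decide whether elliptic twists are needed when $\varphi\le m_{10}\le3\varphi$.

The framework is that of Kronheimer [Kr] and McDuff [M3]. Loops around codimension-two loci are used as generators in [SS, LLW]. The new idea in Theorem B is to count holomorphic tori in families according to the fundamental group of their complement. The knotted tori are braided, as in [FS, EP].

**Remark.** Theorem A(2) conflicts with the assertion in [BL] that $\mathrm{Symp}\cap\mathrm{Diff}_0$ is disconnected for certain one-point blow-ups with $g\ge2$. The maps proposed there push the singular fibre around an essential loop $\gamma$ in the base. Such a map preserves the exceptional sphere $E$ and acts on $\pi_1(X)$, based at $E$, by conjugation by $\gamma$.

It is not homotopic to the identity. Otherwise it would have a lift to the universal cover that commutes with deck transformations and acts trivially on $H_2$. That lift would preserve each lift of $E$, forcing $\gamma$ to be central. The same objection applies to the treatment of point-pushing in [Sh, §2.2]. Our proofs use neither paper.

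## 2. Conventions and standard tools

Fix the deformation class of $\omega$. Let $\mathcal A$ be the open set of almost complex structures tamed by some form in it. Let $\mathcal C$ be the set of real classes $a$ with $a^2>0$, $a\cdot[\omega]>0$, and $a\cdot E>0$ for all exceptional classes $E$. The hyperplanes orthogonal to integral classes of square $-1$ or $-2$ are locally finite in the positive cone. Hence $\mathcal C$ is open and convex. We say that $a$ *tames* $J$ if it contains a closed form taming $J$.

A *family* over a compact manifold $B$ is a smooth $X$-bundle with smoothly varying symplectic forms on the fibres, in the given deformation class. The cohomology $H^2$ of the fibres is identified with $H^2(X)$, but the class of the form may vary. A family of constant class has a monodromy $\pi_1B\to\pi_0\mathrm{Symp}$.

Conversely, suppose a fibrewise almost complex structure is tamed by $a$ on every fibre. Then the fibrewise taming forms of class $a$ form a nonempty convex set, so there is a well-defined *$a$-monodromy*.

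A *curve* is an irreducible simple holomorphic curve. If its geometric genus is $h$, its index is $\operatorname{ind}C=2(c_1(C)+h-1)$. We use the following standard facts.

**(F1) Transversality** [MS2]. Call a fibrewise tame $J$ *regular* if the parametrised moduli spaces of curves of negative index, and of pairs of distinct such curves in one fibre, are cut out transversally over $B$ and $\partial B$. Regular structures are dense, also relative to regular boundary values. For regular $J$:

* if $\dim B\le1$, there is no curve of negative index;
* if $\dim B\le3$, each fibre contains at most one such curve, and it has index $-2$;
* if $\dim B=2$, only countably many fibres contain one.

**(F2) Existence of curves** [Ta, LL, M2]. For every $J\in\mathcal A$, each exceptional class is represented by a union of $J$-spheres. For each rational class $e\in\mathcal C$ there is $N>0$, independent of $J$, such that $Ne$ is a sum of classes of $J$-curves.

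**(F3) Blowing up and down** [MS1, LP, M2]. A subbundle of symplectic exceptional spheres can be blown down to a bundle of symplectic balls with structure group $U(2)$, and conversely. Every section is the centre of a bundle of sufficiently small balls. This bundle is unique up to shrinking and isotopy, also relative to the boundary. Shrinking the balls deforms the blown-up family.

Cohomologous deformation-equivalent forms on $X$ are isotopic, and the space of embeddings of a ball of given size is connected.

**(F4) Minimal exceptional classes** [Pi, Lemma 1.2]. If $b_2\ge3$, an exceptional class of minimal area is represented by an embedded sphere for every tame $J$. So in a family of constant class it is represented by a subbundle of symplectic spheres, which can be prescribed over $\partial B$. For a reduced class on $X_n$ with $n\ge3$, the class $E_n$ has minimal area [KK].

**(F5) Roots** ([LW]; see also [LLW, §2.1]). The simple roots of $X_n$ are $E_i-E_{i+1}$ and, if $n\geq3$, $H-E_1-E_2-E_3$. Their reflections generate a Weyl group $W$, realised by diffeomorphisms preserving the deformation class. Thus each $wH$, $w\in W$, is represented by a union of $J$-spheres for every $J\in\mathcal A$.

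The class of a smoothly embedded sphere with square $-2$ and $c_1=0$ is a root. It is therefore a nonnegative or a nonpositive combination of simple roots.

## 3. A Nakai–Moishezon criterion

**Theorem 3.1.** *A class $a\in\mathcal C$ tames $J\in\mathcal A$ if and only if $a\cdot C>0$ for every $J$-curve $C$.*

Related criteria appear in [Zh, WWZ, OA]. We give a direct proof of the form we need. It uses Sullivan's duality [Su], a smoothing estimate in the spirit of Demailly [De], and an argument of Skoda–El Mir type (compare [El]).

Fix a Hermitian metric. A *positive cycle* is a functional
$$T(\alpha)=\int\alpha(v,Jv)\,d\mu(v)$$
on 2-forms that vanishes on exact forms, where $\mu$ is a finite positive measure on the unit tangent bundle. It can be evaluated on cohomology classes. For a curve $C$, let $T_C$ be the functional given by the part of $\mu$ lying over $C$.

**Lemma 3.2.** *$T_C$ is a nonnegative multiple of integration over $C$. If $T_C=0$, then $T([C])\ge0$.*

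*Proof.* Below, $M$ and $c$ denote positive constants independent of the small parameter $r$.

*Step 1: almost positive forms dual to $C$.* Choose a unitary connection on $TX$. Take the Mathai–Quillen Thom form [MQ], radially compressed into the disc bundle of radius $r$. In terms of the fibre coordinate $w$ and its covariant differential $Dw$, it is
$$\tau_r=r^{-4}h(|w|/r)\,Dw^1Dw^2Dw^3Dw^4+O(r^{-2}),$$
with $h>0$ on $[0,1)$. The error consists of the terms containing curvature, which have at most two factors $Dw^j$.

Pull $\tau_r$ back to $X\times X$ by $w(x,y)=\exp_x^{-1}y$, and integrate over $x$ in the normalisation of $C$. This gives a closed 2-form $\eta_r$ dual to $C$ and supported within distance $r$ of $C$.

Let $\xi$ be a unit tangent vector of $C$ at $x$, and let $v\in T_yX$ be a unit vector, with $d(x,y)\le r$. In a local unitary trivialisation, $Dw(\xi,v)=v-\xi+O(r)$. So in a unitary basis beginning with $-\xi$, the real-linear map $Dw:\mathbb C\xi\oplus\mathbb Cv\to T_xX$ is
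$$\begin{pmatrix}1&*\\0&v^\perp\end{pmatrix}+O(r),$$
where $v^\perp\in\mathbb C$ is the component of $v$ normal to $\mathbb C\xi$. The Schur complement is a map $t\mapsto(v^\perp+O(r))t+O(r)\bar t$. The real determinant is therefore at least $\frac14|v^\perp|^2-Mr^2$.

By monotonicity, $\operatorname{area}(C\cap B_r(y))\le Mr^2$. Hence
$$\eta_r(v,Jv)\ge\frac1{4r^4}\int_Ch\big(d(x,y)/r\big)\,|v^\perp|^2\,dA(x)-M. \tag{2}$$
In particular, $\eta_r(v,Jv)\ge-M$. If $T_C=0$, the mass of $\mu$ over the support of $\eta_r$ tends to zero. So $T([C])=T(\eta_r)\ge0$.

*Step 2: smooth points of $C$.* Work in a small relatively compact chart $U$ where $C=\{\zeta=0\}$ and $d\zeta$ is complex linear along $C$. If $d(y,C)\le r/4$, then (2) gives $\eta_r(v,Jv)\ge cr^{-2}|d\zeta(v)|^2-M$. Since $T(\eta_r)$ is independent of $r$,
$$\int_{U\cap\{|\zeta|\le r\}}\big(|d\zeta(v)|^2+|d\zeta(Jv)|^2\big)\,d\mu\le Mr^2. \tag{3}$$
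Thus over $C\cap U$ the measure $\mu$ is carried by vectors tangent to $C$.

Let $\chi_r=\chi(|\zeta|/r)$, where $\chi=1$ near $0$ and $\chi=0$ on $[1,\infty)$. For a 1-form $\beta$ supported in $U$, Cauchy–Schwarz and (3) give
$$|T(\chi_r\,d\beta)|=|T(d\chi_r\wedge\beta)|\le M\,\mu\big(U\cap\{0<|\zeta|\le r\}\big)^{1/2}\longrightarrow0 .$$
So $T_C(d\beta)=0$. The smooth part of $C$ is connected, so on it $T_C$ is a constant multiple of integration.

*Step 3: singular points.* Given $p\in X$, take a 1-form $\lambda$ with $\lambda(p)=0$ and $d\lambda$ taming $J$ at $p$. The forms $d\big(\chi(d(p,\cdot)/r)\lambda\big)$ are exact and uniformly bounded. Dominated convergence shows that $\mu$ has no mass over $p$. ∎

*Proof of Theorem 3.1.* Necessity is clear. The classes taming $J$ form an open convex cone $\mathcal K\subset\mathcal C$. Suppose $a$ is positive on all curves but $a\notin\mathcal K$. A segment from $\mathcal K$ to $a$ contains a point $b\in\partial\mathcal K$. This point lies in $\mathcal C$ and is positive on all curves.

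Use Hahn–Banach to separate the functions $\alpha(v,Jv)$ with $[\alpha]=b$ from the strictly positive functions. This gives a nonzero positive cycle $T$ with $T(b)\le0$.

Choose a small $\kappa\in\mathcal K$ such that $b-\kappa\in\mathcal C$ is rational. Then $T(b-\kappa)<0$, so by (F2) we have $T([C])<0$ for some curve $C$. By Lemma 3.2, $T_C=t\int_C$ with $t>0$, and $T-T_C$ is a positive cycle. Positive cycles are nonnegative on $\overline{\mathcal K}$. Hence $T(b)\ge t\,b\cdot C>0$, a contradiction. ∎

## 4. Curves that obstruct taming

Throughout this section, $a\in\mathcal C$.

**Lemma 4.1.** *If $C$ is a curve with $a\cdot C\le0$, then $\operatorname{ind}C\le-2$. If equality holds, $C$ is an embedded $(-2)$-sphere or an embedded $(-1)$-torus.*

*Proof.* The light cone lemma gives $C^2<0$. Adjunction gives $C^2=\frac12\operatorname{ind}C+h-1+2\delta$, where $\delta\ge0$ vanishes exactly when $C$ is embedded. If $\operatorname{ind}C\ge0$, then $C$ is an exceptional sphere, contrary to $a\in\mathcal C$. If $\operatorname{ind}C=-2$, then $\delta=0$ and $h\le1$. ∎

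In particular, a structure with no curve of negative index is tamed by every class in $\mathcal C$.

**Lemma 4.2.** *Let $J_\nu\to J$ in $\mathcal A$, and let $C_\nu$ be $J_\nu$-curves with $a\cdot C_\nu\le0$. Then a subsequence has constant homology class and Gromov converges.*

*Proof.* Choose a small class $\kappa$ taming $J$ such that $e=a-\kappa\in\mathcal C$ is rational. For large $\nu$, one form in $\kappa$ tames all $J_\nu$, and $e\cdot C_\nu<0$. So $C_\nu$ is a component of the representative of $Ne$ from (F2). This bounds its area. Only finitely many classes can then occur, and adjunction bounds the genus. ∎

**Lemma 4.3.** *Let $C$ be a curve of genus one with $c_1(C)=-1$.*

1. *If $g\ge2$, then $C^2\ne-1$.*
2. *If $X=X_n$ and $C=dH-\sum k_iE_i$, then at least ten of the $k_i$ are nonzero.*
3. *If $X=X_n$, $C^2=-1$, and $a$ is reduced with $m_{10}<\varphi$, then $a\cdot C>0$.*

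*Proof.* (1) Let $S$ be the fibre class. A torus has degree zero over the base, so $C$ lies in the span of $S$ and the $E_i$. The equations $C^2=c_1(C)=-1$ would force $-C$ to be one of the exceptional classes $E_i$, $S-E_i$. Then $C$ would have negative area.

(2) Positivity of intersections with unions of spheres gives $d\ge0$. We have $\sum k_i=3d+1$, and adjunction gives $\sum k_i^2\le d^2+1$. If at most nine $k_i$ are nonzero, Cauchy–Schwarz gives $d\le1$. For $d=1$ we get $4\le\sum k_i^2\le2$. For $d=0$ we get $C=-E_i$. Both are impossible.

(3) By (2), $n\geq10$. By (F2) and (F5), all coefficients $d,k_i$ of all classes in the orbit $WC$ are nonnegative. Choose $C_0$ in this orbit with $d$ minimal and $k_1\ge k_2\ge\cdots$. Then $d\ge k_1+k_2+k_3$. Put $m=k_3$ and $t=d-3m$. From
$$d^2+1=\sum k_i^2\le k_1^2+k_2^2+m(3d+1-k_1-k_2)$$
we obtain
$$dt+1\le k_1(k_1-m)+k_2(k_2-m)+m\le k_1t+m .$$
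Since $d-k_1\ge2m$, this forces $m\ge1$ and $t=0$. So $k_1=m$, $\sum k_i=9m+1$ and $\sum k_i(m-k_i)=m-1$. Each $k_i\notin\{0,m\}$ contributes at least $m-1$ to the last sum. Hence
$$C_0=m(3H-E_1-\dots-E_9)-E_{10}.$$
This class is nonnegative on the simple roots, so $C-C_0$ is a nonnegative combination of simple roots. Thus $a\cdot C\ge a\cdot C_0=m\varphi-m_{10}>0$. ∎

**Lemma 4.4.** *Let $J_z$ be a regular family over a disc. Suppose $J_0$ has an embedded $(-2)$-sphere $C$ with $a\cdot C=0$. Then $a$ tames $J_z$ for small $z\ne0$, and the $a$-monodromy around $0$ is $\tau_L^{\pm2}$ for a Lagrangian sphere $L$.*

*Proof.* The sphere $C$ is the only $J_0$-curve of negative index. By Theorem 3.1 and Lemma 4.1, $J_0$ is tamed by a form $\sigma$ of class $a-\epsilon C$, for small $\epsilon>0$.

*A model disc.* Let $Q_\lambda=\{x\in\mathbb C^3:\sum x_i^2=\lambda\}$. By the symplectic neighbourhood theorem, a neighbourhood of $C$ is the region $|x|<3\rho$ in the minimal resolution of $Q_0$, with Kähler form $dd^c(|x|^2+c\log|x|^2)$ for a suitable $c>0$. Let $J'$ be a $\sigma$-tame structure that is standard there.

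Replace $\log|x|^2$ by a smooth convex nondecreasing function of it, constant near $x=0$ and unchanged for $|x|\ge\rho$. This gives a Kähler form on $\mathbb C^3$ that is standard near $0$. For small $\lambda$, replace the neighbourhood of $C$ by the corresponding part of $Q_\lambda$ with this form. Glue along $2\rho<|x|<3\rho$ by symplectic parallel transport, and interpolate the almost complex structures there.

The result is a degeneration with one node. Its monodromy is the Dehn twist $\tau_L$ along the vanishing cycle [Se].

Put $\lambda=z^2$ and take a small resolution. We obtain a smooth disc $J'_z$ with $J'_0=J'$. It is transverse to the locus where $C$ is holomorphic, because $C$ has normal bundle $\mathcal O(-1)^2$ in the threefold. For $z\ne0$, the class of the constructed taming form agrees with $[\sigma]$ on $C^\perp$ and vanishes on $C$. So it equals $a$, and the $a$-monodromy of the model is $\tau_L^2$.

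*Comparison.* Join $J_0$ to $J'$ by $\sigma$-tame structures $J_{s,0}$ for which $C$ is holomorphic. Every other $J_{s,0}$-curve has positive $a$-area, since $a=[\sigma]+\epsilon C$. For each $s$, the normal operator of $C$ has zero kernel and two-dimensional cokernel. So, after possibly reversing the orientation of the model, we can join the two discs by transverse discs $J_{s,z}$.

We claim that $a$ tames $J_{s,z}$ for all $s$ and all sufficiently small $z\ne0$. Otherwise Theorem 3.1 and Lemma 4.2 give convergent curves $C_\nu$ with $a\cdot C_\nu\le0$ at parameters $(s_\nu,z_\nu)$, where $0\ne z_\nu\to0$. Their limit is supported on $C$, so $[C_\nu]=k[C]$. Adjunction forces $k=1$ and $C_\nu$ to be a sphere, so the convergence is smooth. Transversality then gives $z_\nu=0$, a contradiction.

The two monodromies are therefore conjugate. ∎

## 5. Proof of Theorem A

The Torelli group of $S^2\times S^2$ is trivial [Gr, AM], so we exclude this manifold. Put $a=[\omega]$, and take it reduced if $g=0$.

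**Proposition 5.1.** *The mapping torus of $f$ extends to a family over the disc such that every fibre class $b$ has the following property:*
$$\text{if $C$ is a holomorphic $(-2)$-sphere and } b\cdot C>0,\text{ then } a\cdot C\ge0. \tag{4}$$

*Proof.* If $g\ge1$, then $X$ is an $n$-fold blow-up of an $S^2$-bundle over a surface $Y$, with fibre class $S$. Exchanging $E_i$ with $S-E_i$ where necessary, assume $a\cdot E_i\le\frac12a\cdot S$.

Let $P\to S^1$ be the mapping torus. For a regular fibrewise $J$, every sphere has $c_1\geq1$. So the $E_i$ are represented by disjoint subbundles $\mathcal E_i$ of embedded spheres. Blow them down. We obtain a family $\bar P$ with sections $p_i$, whose fibre $\bar X$ is $\mathbb{CP}^2$ or an $S^2$-bundle over $Y$. We first extend $\bar P$ and the $p_i$ over the disc.

*The case $g=0$.* The group $\mathrm{Symp}(\mathbb{CP}^2)$ is connected [Gr], and $\mathbb{CP}^2$ is simply connected. So the extension exists, with constant class.

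*The case $g\ge1$.* Holomorphic rulings [M1] make $\bar P$ an $S^2$-bundle over a surface bundle $Q\to S^1$. Let $q:P\to Q$ be the induced map and $\pi:X\to Y$ its restriction to one fibre. Since $f$ is homotopic to the identity, $P$ is fibre homotopy equivalent to $X\times S^1$.

The monodromy of $Q$ is thus trivial in $\mathrm{Out}(\pi_1Y)$, so $Q\cong Y\times S^1$. We may assume that $q_*$ respects the product decompositions of the fundamental groups. This is automatic for $g\ge2$; for $g=1$, change the trivialisation of $Q$ by a loop of translations. Since $Q$ is aspherical, $q\simeq\pi\times\mathrm{id}$.

The map $\mathcal E_i\cong S^2\times S^1\to X$ sends the circle to an element $\gamma_i\in\pi_1X$ fixing $[E_i]\in\pi_2X=H_2(\tilde X)$. Distinct lifts of $E_i$ to the universal cover $\tilde X$ are disjoint and have square $-1$, so they are not homologous. Hence $\gamma_i=1$, and the map lifts to $\tilde X$. As $H_3(\tilde X;\mathbb Z_2)=0$, we get $[\mathcal E_i]=[E_i]\times[S^1]$ modulo 2. Its Poincaré dual is therefore pulled back from $X$.

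Let $w\in H^2(Q;\mathbb Z_2)$ be the Stiefel–Whitney class of the bundle $\bar P\to Q$. Then
$$w_2(P)=q^*w+\sum\mathrm{PD}[\mathcal E_i].$$
By homotopy invariance of Stiefel–Whitney classes, $w_2(P)$ is pulled back from $X$. Hence $w$ is pulled back from $Y$. (This is the vanishing of Shevchishin's secondary class.)

Oriented $S^2$-bundles over a 3-manifold are classified by $w$. So $\bar P\cong\bar X\times S^1$, compatibly with the rulings. The sections $p_i$ are null-homotopic in $\bar X$, because $\gamma_i=1$.

By convexity, the fibrewise forms extend to cohomologous closed forms $\sigma_z$, $z\in D^2$, positive on the rulings. Let $\theta$ be the pullback of an area form on $Y$. The forms $\sigma_z+\lambda\theta$ are symplectic for large $\lambda$. For $z\in\partial D^2$ they are symplectic for all $\lambda\ge0$. Attaching a collar in which $\lambda$ decreases to zero gives the extension. The area of $S$ stays constant.

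*Blowing up again.* Make the extended sections disjoint by general position. Blow them up with sizes $s\,a\cdot E_i$ for a small $s>0$. Then attach a collar in which the balls grow to the original ones.

If $g=0$, all the resulting classes are reduced, and (4) follows from (F5). If $g\ge1$, the possible classes $C$ are $\pm(E_i-E_j)$ and $\pm(S-E_i-E_j)$. We have $b\cdot S=a\cdot S$ and $b\cdot E_i=s\,a\cdot E_i$ for some $s\in(0,1]$. So (4) follows from $a\cdot E_i\le\frac12a\cdot S$. ∎

*Proof of Theorem A.* Choose a regular $J$ on this family. Let $Z$ be the set of $z$ for which $a$ does not tame $J_z$. It is compact and lies in the interior of the disc. By Theorem 3.1, Lemma 4.1 and (F1), it is countable. Each of its points carries either a $(-2)$-sphere or a $(-1)$-torus $C$ with $a\cdot C\le0$. In the first case, $a\cdot C=0$ by (4).

Enumerate $Z$. Around the first point not yet covered, choose a small closed disc, disjoint from the earlier ones, whose boundary misses $Z$. By compactness, finitely many such discs cover $Z$.

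On the complement of these discs, the $a$-monodromy is defined. It expresses $f$ as a product of conjugates of the monodromies around them. These are squared Dehn twists or their inverses (Lemma 4.4), or elliptic twists. Both kinds are smoothly trivial, since the bundle extends over each disc. This proves (1).

Under the hypotheses of (2) or (3), Lemma 4.3 excludes the tori. Finally, an irrational $S^2$-bundle has no spherical class of square $-2$, and so no Lagrangian sphere. ∎

## 6. Braided tori

Let $T$ be a torus in a 4-manifold $M$, with trivial normal bundle and simply connected complement. Let $T'\subset T\times D^2$ be a torus that covers $T$ three times, with braid monodromy group $\mathcal B\subset B_3$. Van Kampen's theorem gives
$$\pi_1(M\setminus T')=\langle x_1,x_2,x_3\mid x_1x_2x_3=1,\ \beta(x_i)=x_i\ \ (\beta\in\mathcal B)\rangle. \tag{5}$$
Here the braid generator $\sigma_i$ acts by $x_i\mapsto x_ix_{i+1}x_i^{-1}$ and $x_{i+1}\mapsto x_i$.

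Let $k\equiv1\pmod3$ be prime. The braid $\beta_k=(\sigma_1\sigma_2^{-1})^k$ induces a 3-cycle. Let $T$ be a smooth fibre of a rational elliptic surface $X_9$, of class $F=3H-E_1-\dots-E_9$. In a symplectic product neighbourhood $S^1\times(S^1\times D^2)$ of $T$, let $T_k$ be the product of $S^1$ with the closure of $\beta_k$. It is a symplectic torus of class $3F$. Put $G_k=\pi_1(X_9\setminus T_k)$.

**Lemma 6.1.** *The groups $G_k$ are nonabelian and pairwise nonisomorphic.*

*Proof.* Let $p\equiv1\pmod3$ be prime. We show that $G_k$ surjects onto the nonabelian affine group $\mathbb F_p\rtimes\mathbb Z_3$ exactly when $p=k$.

The $x_i$ are conjugate in $G_k$. A surjection therefore sends them to maps $y\mapsto\zeta y+(1-\zeta)u_i$, where $\zeta$ is a primitive cube root of unity and the $u_i$ are not all equal. Conversely, any such maps generate the affine group.

The relation $x_1x_2x_3=1$ reads $u_1+\zeta u_2+\zeta^2u_3=0$. This plane has basis $e=(1,1,1)$ and $v=(1,\zeta,\zeta^2)$. Precomposition with $\sigma_i$ replaces $(u_i,u_{i+1})$ by $((1-\zeta)u_i+\zeta u_{i+1},\,u_i)$. Both generators fix $e$, and
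$$\sigma_1:v\mapsto-\zeta v-\zeta e,\qquad\sigma_2:v\mapsto-\zeta v-\zeta^2e .$$
So $\sigma_1\sigma_2^{-1}$ acts by a nontrivial unipotent matrix. Its $k$-th power fixes a vector outside $\mathbb F_pe$ exactly when $p\mid k$. ∎

The next lemma shows that such tori cannot collapse holomorphically onto a triple cover. The rescaling resembles Taubes's analysis of multiply covered tori [Ta].

**Lemma 6.2.** *Let $J_\nu\to J$ smoothly on $M$. Let $T$ be an embedded $J$-holomorphic torus with $T^2=0$ and simply connected complement. Suppose embedded $J_\nu$-holomorphic tori $T_\nu$ converge smoothly to a triple covering $\phi:\Sigma\to T$. Then $\pi_1(M\setminus T_\nu)$ is cyclic for large $\nu$.*

*Proof.* Identify a neighbourhood of $T$ with $T\times\mathbb C$, so that $J$ is the product structure along $T$. Parametrise $T_\nu$ as $(\phi,s_\nu)$, with $s_\nu\to0$ smoothly. Holomorphicity is an equation
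$$\bar\partial s_\nu=R_\nu(\phi,s_\nu,\partial s_\nu),$$
where $R_\nu\to R$ smoothly and $R(\cdot,0,\cdot)=0$.

Let $\delta$ generate the deck group. Then $\delta^*s_\nu$ solves the same equation. The difference $\xi_\nu=\delta^*s_\nu-s_\nu$ is nonzero, because $T_\nu$ is embedded. It satisfies a real-linear equation
$$\bar\partial\xi_\nu=\alpha_\nu\xi_\nu+\alpha'_\nu\,\partial\xi_\nu ,$$
where $\alpha'_\nu\to0$ and $\alpha_\nu$ converges to a $\delta$-invariant coefficient $\alpha$. By elliptic estimates, a subsequence of $\xi_\nu/\|\xi_\nu\|_{L^2}$ converges smoothly to some $\xi\ne0$ with
$$\bar\partial\xi=\alpha\xi,\qquad \xi+\delta^*\xi+(\delta^*)^2\xi=0 .$$

The second equation shows that the solutions $\xi$ and $\delta^*\xi$ are linearly independent over $\mathbb R$. A nonzero solution of the first equation has only positive zeros, and so has none, since the bundle is trivial. Hence $\xi$ and $\delta^*\xi$ are linearly independent at every point.

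This argument applies to every subsequence. So for large $\nu$, the three points of $T_\nu$ in each normal plane are never collinear.

The space of unordered noncollinear triples in $\mathbb C$ is $\mathrm{Aff}^+(\mathbb R^2)/\mathbb Z_3\simeq SO(2)/\mathbb Z_3$. Therefore, up to conjugacy, $\mathcal B$ lies in the group generated by the rotation braid $\sigma_1\sigma_2$. Since $T_\nu$ is connected, $\mathcal B$ contains a power of this braid with exponent prime to 3. The cube of the braid acts by conjugation by $x_1x_2x_3$.

So the relations (5) imply those for $\beta=\sigma_1\sigma_2$. These give $x_1=x_2=x_3$. ∎

## 7. Proof of Theorem B

### 7.1. Counting knotted tori

Let $X=X_{10}$, $E=E_{10}$ and $A=3F-E$. Then $A^2=c_1(A)=-1$ and $A\cdot E=1$. An *$E$-family* is a family together with a subbundle $\mathcal E$ of symplectic spheres of class $E$.

A *straight* structure on an $E$-family is a fibrewise tame $J$ together with a standard model near $\mathcal E$. This means a fibrewise biholomorphism from a neighbourhood of $\mathcal E$ to a neighbourhood of the zero sections in a $U(2)$-bundle with fibre $\mathcal O(-1)$.

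Straight structures exist and extend from $\partial B$ to $B$, because each of the following successive choices is contractible.

1. Choose a tame complex structure on $TX|_E$ preserving $TE$.
2. Choose a complex-linear 1-jet of the identification along $E$, modulo $U(2)$. Such jets form a torsor under an extension of $PGL_2(\mathbb C)$ by $C^\infty(S^2,\mathbb C^*)\ltimes(\text{a vector space})$. This group is homotopy equivalent to its subgroup $U(2)$.
3. Choose a tubular neighbourhood with this jet.
4. Choose a tame extension of the resulting germ of $J$.

Every curve other than $E$ leaves the standard neighbourhood. So (F1) holds among straight structures.

For a straight $J$, contract $\mathcal E$ holomorphically. This gives almost complex manifolds $\bar X_b\cong X_9$ with points $p_b$. A genus-one curve $C$ of class $A$ is embedded, by adjunction. It is the proper transform of an embedded torus $\bar C\ni p_b$ of class $3F$. Put $G(C)=\pi_1(\bar X_b\setminus\bar C)$. The isomorphism class of this group is locally constant on the moduli space.

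Let $\mathcal M$ be the space of such pairs $(b,C)$ with $G(C)$ nonabelian.

**Proposition 7.1.** *If $J$ is straight and regular and $\dim B\le3$, then $\mathcal M$ is compact.*

*Proof.* Take a sequence $(b_\nu,C_\nu)$ in $\mathcal M$. The tori $\bar C_\nu$ have bounded area. So a subsequence converges to a stable map of genus one in some $\bar X_b$, passing through $p_b$.

Let $D$ be a simple curve underlying a component of the limit, and let $\ell\ge0$ be its multiplicity at $p_b$. Its proper transform has Chern number $c_1(D)-\ell$ and index at least $-2$. Thus $c_1(D)\ge\ell$ if $D$ is a sphere, and $c_1(D)\ge\ell-1$ if $D$ is a torus. A torus with $c_1(D)=-1$ would have $\ell=0$, contrary to Lemma 4.3(2). Since $c_1(3F)=0$, every such $D$ has $c_1(D)=0$.

It follows that every sphere $D$ misses $p_b$ and has index $-2$. The component through $p_b$ is a torus whose proper transform also has index $-2$. By (F1), there are no spheres.

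The limit is therefore an unbranched cover of a simple torus $T$, and the convergence is smooth. The class $F$ is primitive, so the degree is 1 or 3. By adjunction, $T$ is embedded.

Suppose the degree is 3, so that $[T]=F$. The class $E_1$ is represented by a union of holomorphic spheres, and $E_1\cdot F=1$. So one of these spheres meets $T$ exactly once, transversally. Hence $\bar X_b\setminus T$ is simply connected. Lemma 6.2 then says that $G(C_\nu)$ is cyclic for large $\nu$, a contradiction.

So the degree is 1, and the sequence converges in $\mathcal M$. ∎

Let $\mathbb G$ be the free abelian group on isomorphism classes of finitely presented nonabelian groups. Consider an $E$-family over a compact oriented surface, such that $A$ has negative area over the boundary. For a regular straight $J$, the set $\mathcal M$ is finite and canonically oriented. Define
$$N=\sum_{(b,C)\in\mathcal M}\pm[G(C)]\in\mathbb G .$$
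Proposition 7.1 for three-dimensional bases shows that $N$ is independent of $J$. It also shows that $N$ is a bordism invariant of $E$-families over closed surfaces. Clearly $N$ is additive under gluing along boundary circles.

### 7.2. Families over the sphere

Fix a blow-up form $\bar\omega$ on $X_9$, of class $\bar a$. Call an $E$-family *special* if all its fibre classes have the form $\bar a-cE$, where $c>0$ may vary.

**Proposition 7.2.** *The values of $N$ on special families over $S^2$ lie in a finitely generated subgroup $\Lambda\subset\mathbb G$.*

*Proof.* Let $M$ be a rational symplectic surface with a base point. Let $\Pi(M)$ be the group of deformation classes of families over $S^2$ with base fibre $M$. It is $\pi_2$ of the Borel construction for $\mathrm{Diff}(M)$ acting on the space of all symplectic forms. Let $\Pi^\bullet(M)$ be the analogous group of families with a section. The kernel of $\Pi^\bullet(M)\to\Pi(M)$ is a quotient of $\pi_2M$.

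Let $V(M)\subset\Pi(M)$ be the image of $\pi_1\mathrm{Symp}(M)$, that is, the subgroup represented by families of constant class. Let $V^\bullet(M)$ be its preimage in $\Pi^\bullet(M)$. If $V(M)$ is finitely generated, so is $V^\bullet(M)$.

Let $M'$ be the blow-up of $M$ along a ball centred at the base point. By (F3), blowing up along the section, with balls of variable size, defines a homomorphism
$$\mathrm{Bl}:\Pi^\bullet(M)\to\Pi(M').$$
If $b_2(M')\ge3$ and the new exceptional class has minimal area, then (F4) gives $V(M')\subset\mathrm{Bl}(V^\bullet(M))$.

Every rational surface with $b_2\ge3$ arises as such an $M'$. For $b_2\le2$, the group $\pi_1\mathrm{Symp}$ is finitely generated [Gr, AM, AGK]. By induction, $V^\bullet(M)$ is finitely generated for every rational $M$.

A special family over $S^2$ blows down to a family of constant class $\bar a$ with a section. As an $E$-family, it therefore deforms to the blow-up of an element of $V^\bullet(X_9,\bar\omega)$. By bordism invariance, $N\circ\mathrm{Bl}$ is a homomorphism on this group. Take $\Lambda$ to be its image. ∎

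### 7.3. Ten points and a generic class

Let $n=10$ and $[\omega]=a=\bar a-m_{10}E$. Assume that the inequalities (1) are strict and that $m_{10}>3\varphi$. The last condition says that $a\cdot A<0$.

By (F5), $(X_9,\bar\omega)$ has no Lagrangian sphere. By Theorem A(3), its Torelli group is trivial.

*The homomorphism.* Let $f\in K(X,\omega)$. By (F4), its mapping torus is an $E$-family. The blown-down family is trivial, and the loop formed by the centres of the balls is contractible. So by (F3), the mapping torus extends to a special family over the disc. Let
$$\Phi(f)\in\mathbb G/\Lambda$$
be the value of $N$ on this family.

Two such fillings can be joined by a cylinder of constant class $a$, over which $\mathcal E$ extends by (F4). The cylinder contains no curve of class $A$. Hence the two values differ by the value of $N$ on a special family over $S^2$, and $\Phi$ is well defined. The same argument with a pair of pants shows that $\Phi$ is a homomorphism.

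*The image.* Choose a compatible almost complex structure on the rational elliptic surface that makes $T_k$ holomorphic and is standard in a Darboux ball centred on $T_k$. Perform a small blow-up at the centre. This gives a straight $J_0\in\mathcal A$ with a torus $C$ of class $A$ and $G(C)=G_k$.

Take a disc of straight structures through $J_0$ that is transverse at $C$, and perturb it to be regular. After recentring, we have a regular disc $J_z$ with a point $(0,C)\in\mathcal M$ such that $G(C)=G_k$.

The torus $C$ is the only $J_0$-curve of negative index. For $0<c<3\varphi$, the class $\bar a-cE\in\mathcal C$ is positive on $C$. So it tames $J_0$, by Theorem 3.1. Using (F1) and Proposition 7.1, shrink the disc so that:

* one form of class $\bar a-cE$ tames all $J_z$;
* $(0,C)$ is the only point of $\mathcal M$;
* there is no curve of negative index over the boundary circle.

By Theorem 3.1, the structures on the boundary are also tamed by forms of class $a$. Attach a collar on which $J$ is constant in the radial direction and the taming forms are interpolated linearly.

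The result is a special family over the disc, whose boundary has constant class $a$. Its boundary monodromy is an elliptic twist $f_k\in K(X,\omega)$, and
$$\Phi(f_k)=\pm[G_k].$$

The finitely generated group $\Lambda$ involves only finitely many basis elements of $\mathbb G$. By Lemma 6.1, projection onto the coordinates $[G_k]$ with $k$ large gives a surjection
$$K(X,\omega)\longrightarrow\bigoplus_{\mathbb N}\mathbb Z .$$

### 7.4. The general case

By Theorem A, $K$ equals the Torelli group for every rational surface. Write $K(a)$ for this group in class $a$.

*Nongeneric classes.* We claim that $K(a)$ surjects onto $K(a')$ whenever $a'$ is close enough to $a$. Fix $J_*\in\mathcal A$ with no curve of negative index. Consider fibrewise tamed structures over the circle with base fibre $J_*$ and no curve of negative index. Each has both an $a$-monodromy and an $a'$-monodromy, and every element of either group arises in this way.

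If the $a$-monodromy is trivial, the loop bounds a regular disc tamed by $a$. By Lemma 4.1, a curve over this disc with $a'\cdot C\le0$ would have square $-1$ or $-2$. Since $a\cdot C>0$, local finiteness of the corresponding hyperplanes excludes this for $a'$ near $a$. So $a'$ tames the whole disc, and the $a'$-monodromy is trivial. This proves the claim.

Choosing $a'$ with strict inequalities (1) gives the surjection of Theorem B for $n=10$.

*More than ten points.* By (F4), mapping tori can be blown down along $E_n$, uniquely up to isotopy. This defines a homomorphism from the Torelli group of $X_n$ to that of $X_{n-1}$. It is onto, because the space of embeddings of the ball is connected (F3). Iterating reduces the statement to $n=10$.

Finally, $K(X_n,\omega)$ has finite index in $\pi_0\mathrm{Symp}(X_n,\omega)$, because only finitely many isometries of a Lorentzian lattice fix a class of positive square. So $\pi_0\mathrm{Symp}(X_n,\omega)$ is not finitely generated either. If the inequalities (1) are strict, no root has area zero, and by (F5) there is no Lagrangian sphere. ∎

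## References

[AGK] M. Abreu, G. Granja, N. Kitchloo, *Compatible complex structures on symplectic rational ruled surfaces*, Duke Math. J. 148 (2009).

[AM] M. Abreu, D. McDuff, *Topology of symplectomorphism groups of rational ruled surfaces*, J. Amer. Math. Soc. 13 (2000).

[BL] O. Buse, J. Li, *Symplectic isotopy on non-minimal ruled surfaces*, arXiv:2010.04616; see also arXiv:2202.06795.

[Bu] O. Buse, *Negative inflation and stability in symplectomorphism groups of ruled surfaces*, J. Symplectic Geom. 9 (2011).

[De] J.-P. Demailly, *Regularization of closed positive currents and intersection theory*, J. Algebraic Geom. 1 (1992).

[El] F. Elkhadhra, *J-pluripolar subsets and currents on almost complex manifolds*, Math. Z. 264 (2010).

[EP] T. Etgü, B. D. Park, *Non-isotopic symplectic tori in the same homology class*, Trans. Amer. Math. Soc. 356 (2004).

[FS] R. Fintushel, R. Stern, *Symplectic surfaces in a given homology class*, J. Differential Geom. 52 (1999).

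[Gr] M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. 82 (1985).

[KK] Y. Karshon, L. Kessler, *Distinguishing symplectic blowups of the complex projective plane*, J. Symplectic Geom. 15 (2017).

[KLMM] H. Konno, J. Lin, A. Mukherjee, J. Muñoz-Echániz, *Constraints on Lefschetz fibrations with four-dimensional fibers from Seiberg–Witten theory*, arXiv:2511.00601.

[Kr] P. Kronheimer, *Some non-trivial families of symplectic structures*, preprint.

[LL] T.-J. Li, A.-K. Liu, *Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$*, J. Differential Geom. 58 (2001).

[LLW] J. Li, T.-J. Li, W. Wu, *Symplectic Torelli groups of rational surfaces*, arXiv:2212.01873.

[LP] F. Lalonde, M. Pinsonnault, *The topology of the space of symplectic balls in rational 4-manifolds*, Duke Math. J. 122 (2004).

[LW] T.-J. Li, W. Wu, *Lagrangian spheres, symplectic surfaces and the symplectic mapping class group*, Geom. Topol. 16 (2012).

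[M1] D. McDuff, *The structure of rational and ruled symplectic 4-manifolds*, J. Amer. Math. Soc. 3 (1990).

[M2] D. McDuff, *From symplectic deformation to isotopy*, in Topics in Symplectic 4-Manifolds, International Press, 1998.

[M3] D. McDuff, *Symplectomorphism groups and almost complex structures*, in Essays on Geometry and Related Topics, 2001.

[MQ] V. Mathai, D. Quillen, *Superconnections, Thom classes, and equivariant differential forms*, Topology 25 (1986).

[MS1] D. McDuff, D. Salamon, *Introduction to Symplectic Topology*, 3rd ed., Oxford, 2017.

[MS2] D. McDuff, D. Salamon, *J-holomorphic Curves and Symplectic Topology*, 2nd ed., AMS, 2012.

[OA] OpenAI, *Taming implies compatibility on four-manifolds*, preprint, 2026.

[Pi] M. Pinsonnault, *Maximal compact tori in the Hamiltonian group of 4-dimensional symplectic manifolds*, J. Mod. Dyn. 2 (2008).

[Se] P. Seidel, *Lectures on four-dimensional Dehn twists*, arXiv:math/0309012.

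[Sh] V. Shevchishin, *Secondary Stiefel–Whitney class and diffeomorphisms of rational and ruled symplectic 4-manifolds*, arXiv:0904.0283.

[ShS] N. Sheridan, I. Smith, *Symplectic topology of K3 surfaces via mirror symmetry*, J. Amer. Math. Soc. 33 (2020).

[SS] V. Shevchishin, G. Smirnov, *Elliptic diffeomorphisms of symplectic 4-manifolds*, arXiv:1708.01518.

[Su] D. Sullivan, *Cycles for the dynamical study of foliated manifolds and complex manifolds*, Invent. Math. 36 (1976).

[Ta] C. Taubes, *Seiberg–Witten and Gromov Invariants for Symplectic 4-Manifolds*, International Press, 2000.

[WWZ] H. Wang, K. Wang, P. Zhu, *On closed almost complex four manifolds*, arXiv:2305.09213.

[Zh] W. Zhang, *The curve cone of almost complex 4-manifolds*, arXiv:1501.06744.
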